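\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title{Exotic $s$-cobordisms and finite order symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the smooth 4-dimensional $s$-cobordism theorem is false for orientable manifolds.
If the fundamental group of a closed orientable 3-manifold $Y$ contains an element of order $4$, then $Y\times[0,1]$ has infinitely many smooth structures.
This applies to the lens space $L(4,1)$ and to the Poincar\'e sphere.
The examples give finite group actions on homotopy 4-spheres which are topologically linear but not smoothly linear.
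The same construction gives infinitely many exotic actions of $\Z/n$ on the standard 4-sphere for every $n>1$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Cobordism and cork.}
Manifolds are smooth and compact unless we say otherwise, and $I=[0,1]$.
An $s$-cobordism of dimension at least $6$ is a product.
Donaldson \cite{D} showed that this fails in dimension $5$.
In the simply-connected case the failure can be confined to a {\it cork}, a contractible 4-manifold with a boundary diffeomorphism that does not extend smoothly \cite{A,CFHS,Mat}.

Much less is known one dimension lower, for cobordisms between 3-manifolds.
Cappell and Shaneson \cite{CS} found {\it topological} $s$-cobordisms of certain spherical space forms which are not topological products; see also \cite{KS}.
To our knowledge, no {\it smooth} $s$-cobordism between closed orientable 3-manifolds has been shown to differ from the product.
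For $S^3$ the question is the smooth 4-dimensional Poincar\'e conjecture.

\subsection{Finite order symmetry.}
\label{sym}
Tange \cite{T} constructed corks of every finite order, and Auckly, Kim, Melvin and Ruberman \cite{AKMR} constructed $G$-corks for all finite $G\subset SO(4)$.
Later developments include \cite{G,MS}.
In these works a symmetry of the boundary of a contractible 4-manifold reveals an exotic structure inside.
The boundary is never $S^3$, since every diffeomorphism of $S^3$ extends over $B^4$.

One can still ask whether a finite symmetry of $S^3$ has exotic {\it extensions}.
Let a finite group $G\subset SO(4)$ act freely on $S^3$, put $Y=S^3/G$, and let $W$ be homeomorphic to $Y\times I$ relative to the boundary.
Capping the universal cover of $W$ with two linear balls gives a homotopy 4-sphere $S(W)$.
It carries a smooth $G$-action which is free away from two fixed points and is topologically conjugate to a linear action.
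If this action is smoothly linear, then $W$ is a product.
W.~Chen proved that symplectic $s$-cobordisms of spherical space forms are products, and proposed the following.

\begin{conj}[\cite{C}]
\label{chen}
A smooth $s$-cobordism of spherical space forms is a product if its universal cover is a product.
\end{conj}

\subsection{Aims.}
Our aim is to construct exotic smooth structures on $Y\times I$, and from them exotic symmetries of finite order.
The smooth structures will be changed along a single loop of order $4$.

\subsection{Results.}
\begin{thm}
\label{main}
Let $Y$ be a closed connected orientable 3-manifold such that $\pi_1(Y)$ contains an element of order $4$.
Then there are smooth cobordisms $W_1,W_2,\dots$ from $Y$ to $Y$ with the following properties.
\begin{enumerate}
\item Each $W_k$ is homeomorphic to $Y\times I$ relative to the boundary.
\item The $W_k$ represent infinitely many diffeomorphism types.
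\end{enumerate}
In particular, the smooth 4-dimensional $s$-cobordism theorem is false for orientable manifolds.
\end{thm}

In (2) no condition is placed on the diffeomorphisms along the boundary.
For spherical space forms we can say more.

\begin{thm}
\label{spherical}
Let $Y=S^3/G$ be a spherical space form with $|G|$ divisible by $4$, and let $k\ge1$.
\begin{enumerate}
\item $W_k$ is not a product.
It is not even invertible: there is no cobordism $W'$ such that $W_k\cup_YW'$ is diffeomorphic to $Y\times I$.
\item The topologically linear $G$-actions on the homotopy spheres $S(W_k)$ represent infinitely many smooth conjugacy classes.
None of them preserves a metric of positive scalar curvature.
\end{enumerate}
\end{thm}

\begin{cor}
\label{dich}
Conjecture~\ref{chen} and the smooth 4-dimensional Poincar\'e conjecture are not both true.
\end{cor}

We do not know whether $S(W_k)$ is diffeomorphic to $S^4$.

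\subsection{More exotic actions.}
If the topological type of the action is allowed to be non-linear, then we can identify the sphere, and every order occurs.
By a {\it rotation} we mean an element of $SO(5)$ whose fixed set in $S^4$ is a 2-sphere.

\begin{thm}
\label{action}
Let $G\subset SO(5)$ be a finite group containing a rotation, for example $G=\Z/n$ with $n>1$.
Then there are infinitely many smooth, effective, orientation-preserving $G$-actions on the standard $S^4$ which are topologically conjugate to one another but pairwise not smoothly conjugate.
\end{thm}

The classical non-linear cyclic actions on $S^4$ \cite{Gi} are distinguished topologically, and the exotic free involution of \cite{FS} reverses orientation.

\subsection{The method.}
The closest earlier work is Miyazawa's construction of exotic projective planes in $S^4$ \cite{Mi}.
He defines an integer degree using the real Seiberg--Witten equations, finds a 2-knot of degree $3$ whose group becomes cyclic when the square of the meridian is killed, and sums it with an unknotted projective plane.
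All the gauge theory that we use comes from his paper.

The same operation on a loop of order $2$ in $\R P^3\times I$ cannot be detected this way, because the antipodal map of $S^3$ has no real spin structure.
The covering involution of $\R P^3\to L(4,1)$ does have one.
So we need a homology circle of degree $3$ whose group becomes cyclic when the {\it fourth} power of the boundary loop is killed.
We get it from the figure-eight knot.
Changing the loop along which a mapping torus is surgered is an idea of Plotnick \cite{P}.
The use of twins in Section~\ref{standard} follows Montesinos \cite{Mo}, and was applied to Miyazawa's examples in \cite{HKM}.

\section{A 4-manifold $E$ and surgery along a loop}
\subsection{Construction of $E$.}
\label{construct}
The pretzel knot $P(-2,3,7)$ is, up to mirror image, the closure of the 3-braid
$$(\sigma_1\sigma_2)^5\sigma_1^2=(\sigma_1\sigma_2)^6\,\sigma_2^{-1}\sigma_1.$$
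Let $\Sigma$ be its double branched cover and $\tau$ the covering involution.
The braid axis lifts to the binding of an open book on $\Sigma$ whose page is a punctured torus.
The braid $\sigma_2^{-1}\sigma_1$ lifts to the monodromy of the figure-eight knot, and $(\sigma_1\sigma_2)^6$ lifts to the boundary Dehn twist.
Hence the exterior $Q$ of the binding is the figure-eight knot exterior.
If $\mu$ and $\lambda$ are its meridian and longitude, then $\Sigma$ is the Dehn filling of $Q$ with slope $\mu+\epsilon\lambda$, where $\epsilon=\pm1$.
In particular $\Sigma$ is a homology sphere.
The involution $\tau$ preserves every page and acts on $\partial Q$ as translation by $\lambda/2$.

Let
$$M=\Sigma\times\R\,/\,(p,s+1)\sim(\tau(p),s)$$
be the mapping torus, and let $M_Q\subset M$ be the mapping torus of $\tau|_Q$.
Translation in $s$ is a circle action of period $2$.
Its generic orbit $z$ is central in $\pi_1(M)$.
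The 3-torus $\partial M_Q$ has a basis $\mu,\lambda,c$ of linear circles with
\begin{equation}
\label{c}
2c=z+\lambda .
\end{equation}
Here $c$ runs once in the $s$-direction while moving half way along $\lambda$.
It is a section of $M\to S^1$.

\begin{defn}
We put $E=M-\nu(c)$, where $\nu$ denotes an open tubular neighborhood.
\end{defn}

Thus $\partial E=S^1\times S^2$, and the $S^1$-factor represents $c$ in $\pi_1(E)=\pi_1(M)$.
If we remove instead the section through a fixed point of $\tau$, we get a manifold $E_0$.
By Zeeman's theorem \cite{Z}, $E_0$ is the exterior of the 2-twist spin of $P(-2,3,7)$.
We orient $M$, and hence $E$, by this identification.

\begin{lem}
\label{group}
\begin{enumerate}
\item The infinite cyclic cover of $E$ is acyclic.
\item The group $\pi_1(E)/\nc{c^4}$ is cyclic of order $4$, generated by $c$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) $E$ fibers over $S^1$ with fiber the punctured homology sphere $\Sigma$.

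(2) Put $P=\pi_1(\Sigma)$.
The figure-eight knot group is generated by two meridians, so its quotient by $\nc{\mu^2}$ is dihedral.
In $P$ we have $\lambda=\mu^{\mp1}$.
Thus $P/\nc{\lambda^2}$ is a perfect quotient of a dihedral group, and is trivial.

Let $H=\pi_1(E)/\nc{c^4}$.
By (\ref{c}) we have $c^4=z^2\lambda^2$, so $\lambda^2=z^{-2}$ is central in $H$.
Since $\lambda^2$ normally generates $P$, the image of $P$ in $H$ is central.
As $P$ is perfect, this image is trivial.
Finally $\pi_1(E)/P$ is infinite cyclic, generated by $c$.
\end{proof}

\subsection{$E$-surgery.}
Let $\gamma$ be a circle in the interior of an oriented 4-manifold $X$.
An {\it $E$-surgery} on $\gamma$ produces the oriented manifold
$$X_\gamma=(X-\nu(\gamma))\cup E,$$
where $c$ is glued to a parallel of $\gamma$.
Either framing of $\gamma$ may be used.
Using $-E$ in place of $E$ gives a {\it $(-E)$-surgery}.

The identity of $S^1\times S^2$ extends to a map $e:E\to S^1\times B^3$, because the target is a $K(\Z,1)$.
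By Lemma~\ref{group}(1), $e$ is a homology equivalence over $\Z[\Z]$.
It defines a degree one map
$$f:X_\gamma\to X$$
which is a homology equivalence for every local coefficient system on $X$.

\begin{prop}
\label{top}
Let $N$ be a connected oriented 4-manifold with virtually cyclic (possibly finite) fundamental group, and suppose that $\gamma^4=1$ in $\pi_1(N)$.
Then $f:N_\gamma\to N$ is a simple homotopy equivalence, and $N_\gamma$ is homeomorphic to $N$ relative to the boundary.
\end{prop}
\begin{proof}
Put $\pi=\pi_1(N)$.
By van Kampen's theorem $\pi_1(N_\gamma)$ is the pushout of $\pi\leftarrow\Z\to\pi_1(E)$.
Since $\gamma^4=1$, we may replace $\pi_1(E)$ by $\pi_1(E)/\nc{c^4}$.
Lemma~\ref{group}(2) then shows that $f$ is an isomorphism on $\pi_1$.
So $f$ is a homotopy equivalence.
Its torsion is induced from $\mathrm{Wh}(\Z)=0$.

The homology equivalence $e$ is a degree one normal map relative to the boundary.
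The topological normal invariants of $S^1\times B^3$ relative to the boundary form the group
$$\pi_3(G/TOP)\oplus\pi_4(G/TOP)=\Z,$$
which is detected by the signature.
Hence there is a topological normal cobordism $U$ from $e$ to the identity, which is a product along the boundary.
Both ends of $U$ are homology equivalences over $\Z[\Z]$.
So the quadratic kernel of $U$ is a Poincar\'e complex over $\Z[\Z]$, and defines an element $\theta\in L_5^s(\Z[\Z])$ \cite{R}.

Glue $U$ to $(N-\nu(\gamma))\times I$.
This gives a normal cobordism from $f$ to the identity of $N$.
Its quadratic kernel is induced from that of $U$, so its surgery obstruction is the image of $\theta$ in $L_5^s(\Z[\pi])$.
The homomorphism $\Z\to\pi$ factors through $\Z/4$, and $L_5^s(\Z[\Z/4])=0$ (see \cite{HT}).
Therefore 5-dimensional surgery gives a topological $s$-cobordism from $N_\gamma$ to $N$ relative to the boundary.
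Virtually cyclic groups are good, so it is a product by \cite[Theorem~7.1A]{FQ}.
\end{proof}

\subsection{The real degree.}
We recall the invariant of \cite{Mi}.
The underlying equations go back to \cite{TW,N,K}, and the Floer homotopy type to \cite{KMT}.

Let $V$ be a connected oriented 4-manifold with an orientation-preserving involution $\iota$ whose fixed set is a surface or is empty.
A {\it real spin structure} is a spin structure $\mathfrak s$ to which $\iota$ lifts as a map with square $-1$.
Composing the lift with the quaternionic structure gives an antilinear involution on spinors.
Together with $-\iota^*$ on forms, it commutes with the Seiberg--Witten map.

We call $(V,\iota,\mathfrak s)$ {\it admissible} if
\begin{itemize}
\item $\iota^*$ is the identity on $H^*(V;\R)$ and $\sigma(V)=0$, and
\item $\partial V$ is empty, or is $S^1\times S^2$ with $\iota(u,p)=(-u,p)$.
\end{itemize}
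For a closed admissible triple, the invariant part of the Seiberg--Witten map has index zero.
Its finite-dimensional approximation, the real Bauer--Furuta invariant, is a map between spheres of equal dimension.
We write $\deg(V)$ for the absolute value of its degree.

The product metric on $S^1\times S^2$ has positive scalar curvature and no anti-invariant harmonic forms, so its real Floer homotopy type is a sphere.
Thus the relative invariant of an admissible triple with boundary is also a map between spheres of equal dimension, and we define $\deg(V)$ in the same way.

\begin{thm}[Miyazawa \cite{Mi}]
\label{miy}
The number $\deg(V)$ is an invariant of the oriented admissible triple, and has the following properties.
\begin{enumerate}
\item If $V$ is closed and has an invariant metric of positive scalar curvature, then $\deg(V)=1$.
\item If a closed triple $V$ is the union of admissible triples $V_1$ and $V_2$ along $S^1\times S^2$, then $\deg(V)=\deg(V_1)\deg(V_2)$.
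\item The double cover of $S^4$ branched along the 2-twist spin of $P(-2,3,7)$ has degree $3$.
\end{enumerate}
\end{thm}

Item (2) is the case $S^1\times S^2$ of the gluing theorem for real Bauer--Furuta invariants along a 3-manifold with no anti-invariant first cohomology; see also \cite[Section~5]{MPT}.
Item (3) combines two results of \cite{Mi}.
The knot $P(-2,3,7)$ has degree $3$, and its $a$-twist $b$-roll spin has the same degree whenever $a+2b\equiv2\pmod 4$.

For closed $V$ the degree is {\it odd}.
Indeed, the finite-dimensional approximation commutes with the involution which is $-1$ on spinors, and it is a linear isomorphism on the fixed subspace.
By Smith theory its degree is congruent mod $2$ to the degree on the fixed sphere.

Real spin structures for free involutions arise as follows.
Let $X$ be spin, let $\psi:\pi_1(X)\to\Z/4$ be onto, and let $V\to X$ be the double cover defined by $\psi$ mod $2$.
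The covering involution lifts to the pulled-back spin structure with square $+1$.
The 4-fold cover of $X$ is a double cover of $V$, to which the involution lifts with order $4$.
Twisting the pulled-back spin structure by this double cover gives a real spin structure.

In particular, let $X$ be one of $E$, $E_0$, $M$, $S^1\times B^3$, $S^1\times S^2$, and let $\widetilde X$ be its connected double cover.
Then $\widetilde X$ has two spin structures, and exactly one of them is real.
These real spin structures are compatible with restriction.

\begin{lem}
\label{three}
$\deg(\widetilde{S^1\times B^3})=1$ and $\deg(\widetilde E)=3$.
\end{lem}
\begin{proof}
Give $D^2\times S^2$ the involution $(u,p)\mapsto(-u,p)$.
Its union with $\widetilde{S^1\times B^3}$ is $S^4$ with a linear involution.
By Theorem~\ref{miy}(1) and (2), both pieces have degree $1$.
The union $\widetilde E_0\cup(D^2\times S^2)$ is the branched cover in Theorem~\ref{miy}(3), so $\deg(\widetilde E_0)=3$.
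Finally, $\widetilde M$ is obtained from each of $\widetilde E_0$ and $\widetilde E$ by attaching $\widetilde{S^1\times B^3}$.
Hence $\deg(\widetilde E)=\deg(\widetilde M)=\deg(\widetilde E_0)=3$.
\end{proof}

\section{Proofs of main results}
\subsection{A lower bound for the degree.}
Let $X$ be a closed connected orientable 4-manifold and $n\ge1$.
Consider all connected $n$-fold covers $X'\to X$ and all connected unbranched double covers $V\to X'$, with the covering involution, either orientation, and any real spin structure.
Let $D_n(X)$ be the largest degree of an admissible triple of this form, or $0$ if there is none.
There are only finitely many such triples up to isomorphism.
So $D_n(X)$ is finite, and it is a diffeomorphism invariant.
By Theorem~\ref{miy}(1),
\begin{equation}
\label{psc}
D_n(X)\le1\quad\text{if $X$ has a metric of positive scalar curvature.}
\end{equation}

\begin{defn}[Test cover]
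Let $X$ be closed and spin, and let $\gamma\subset X$ be a circle.
A test cover for $(X,\gamma)$ is a finite connected cover $X'\to X$ with a homomorphism $\psi:\pi_1(X')\to\Z/4$ such that
\begin{enumerate}
\item $\gamma$ lifts to a closed loop $\gamma'$ with $\psi(\gamma')=\pm1$, and
\item $H^*(X';\R_\psi)=0$, where $\R_\psi$ is the local system with holonomy $(-1)^\psi$.
\end{enumerate}
\end{defn}

The existence of a test cover of a given degree is invariant under homotopy equivalence.

\begin{lem}
\label{test}
Let $X$ be a closed connected spin 4-manifold which fibers over $S^1$.
Suppose that $\gamma^4=1$, and that $\rho(\gamma)$ has order $4$ for some homomorphism $\rho$ from $\pi_1(X)$ to a finite group.
Then $(X,\gamma)$ has a test cover.
\end{lem}
\begin{proof}
Let $X_1$ be the cover corresponding to $\rho^{-1}\langle\rho(\gamma)\rangle$.
Then $\rho$ restricts to $\psi_1:\pi_1(X_1)\to\Z/4$ with $\psi_1(\gamma)=1$.
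The manifold $X_1$ fibers over $S^1$ with a connected fiber $F$.
Let $\phi:\pi_1(X_1)\to\Z$ be the induced surjection.
Since $\gamma$ has finite order, $\phi(\gamma)=0$.

Let $T$ be the monodromy on the finite-dimensional space $H^*(F;\R_{\psi_1})$.
Let $m\ge1$ be a common multiple of the orders of those eigenvalues of $T$ which are roots of unity.
Then $-1$ is not an eigenvalue of $T^m$.
Let $X'\to X_1$ be the cover corresponding to $\phi^{-1}(m\Z)$, and put $\psi=\psi_1+\phi/m$ mod $4$.
Then $\psi(\gamma)=1$.
The monodromy of $X'$ on $H^*(F;\R_\psi)$ is $-T^m$, which does not have the eigenvalue $1$.
The Wang sequence gives $H^*(X';\R_\psi)=0$.
\end{proof}

\begin{prop}
\label{bound}
Suppose that $(X,\gamma)$ has a test cover of degree $n$.
Let $X^+$ be obtained from $X$ by $E$-surgeries and $(-E)$-surgeries on finitely many disjoint circles.
Suppose that $k$ of them are $E$-surgeries on circles freely homotopic to $\gamma$.
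Then $D_n(X^+)\ge3^k$.
\end{prop}
\begin{proof}
The map $f:X^+\to X$ is onto on $\pi_1$ and is a homology equivalence for all local coefficients on $X$.
It preserves Wu classes, so $X^+$ is spin.
Pull back $X'$ and $\psi$ by $f$.
We get a connected $n$-fold cover $X''$ of $X^+$ with $H^*(X'';\R_\psi)=0$.

Let $V\to X''$ be the double cover defined by $\psi$ mod $2$, with the real spin structure given by $\psi$.
The anti-invariant cohomology of $V$ is $H^*(X'';\R_\psi)=0$.
So $\sigma(V)=\sigma(X'')$.
Since also $\sigma(V)=2\sigma(X'')$, we get $\sigma(V)=0$.
Thus $V$ is admissible.

Each of the $k$ circles has a closed lift to $X'$ on which $\psi$ is odd.
Hence $V$ contains $k$ disjoint invariant copies of $\widetilde E$.
Replace one of them by $\widetilde{S^1\times B^3}$.
The real spin structure extends.
The new triple is admissible, by the Mayer--Vietoris sequence and additivity of the signature.
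By Theorem~\ref{miy}(2) and Lemma~\ref{three}, the degree has been divided by $3$.
After $k$ such steps we reach a closed admissible triple $V^-$ with
$$\deg(V)=3^k\deg(V^-).$$
Since $\deg(V^-)$ is odd, it is at least $1$.
\end{proof}

\subsection{The cobordisms $W_k$.}
\begin{proof}[\bf Proof of Theorem~\ref{main}]
An element of finite order in a free product is conjugate into a factor, and a prime orientable 3-manifold with infinite fundamental group has no torsion in $\pi_1$.
So $Y=Y_0\#Y_1$, where $\pi_1(Y_0)$ is finite and contains an element $\gamma$ of order $4$.
Let $N=(Y_0-\mathrm{int}\,B^3)\times I\subset Y\times I$.
We define $W_k$ to be the result of $E$-surgeries on $k$ disjoint circles in the interior of $N$, each representing $\gamma$.
Applying Proposition~\ref{top} to $N$ successively $k$ times proves (1).

The double $DW_k$ is obtained from $S^1\times Y$ by $k$ $E$-surgeries and $k$ $(-E)$-surgeries on circles homotopic to $\gamma$.
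The manifold $S^1\times Y$ is spin.
Lemma~\ref{test}, applied to the projection $\pi_1(S^1\times Y)\to\pi_1(Y_0)$, gives a test cover.
Its degree $n$ does not depend on $k$.
By Proposition~\ref{bound},
\begin{equation}
\label{growth}
D_n(DW_k)\ge3^k .
\end{equation}
The left side is finite and depends only on the diffeomorphism type of $W_k$.
This proves (2).
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{spherical}]
A Sylow 2-subgroup of $G$ is cyclic or generalized quaternion, so $G$ has an element of order $4$ and $W_k$ is defined.

(1) Suppose that $W_k\cup_YW'$ is diffeomorphic to $Y\times I$.
Glue its two ends so as to obtain $X^+=S^1\times Y$.
Undoing the $k$ surgeries in $W_k$ gives a closed manifold $X$.
By Proposition~\ref{top} applied to $Y\times I\subset X$, the map $X^+\to X$ is a homotopy equivalence.
The cobordism $W_k$ contains one end of the product, so $\gamma$ has order $4$ in $\pi_1(X)\cong\Z\times G$.
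By Lemma~\ref{test} and homotopy invariance, $(X,\gamma)$ has a test cover of some degree $n$.
Proposition~\ref{bound} gives $D_n(S^1\times Y)\ge3^k$.
This contradicts (\ref{psc}).
Taking $W'=Y\times I$ shows that $W_k$ is not a product.

(2) The action on $S(W_k)$ determines $W_k$ up to diffeomorphism: remove invariant balls about the two fixed points and take the quotient.
So the first statement follows from Theorem~\ref{main}.
Suppose that $S(W_k)$ has an invariant metric of positive scalar curvature.
Join $S(W_k)$ to its mirror image by a connected sum neck at each fixed point.
The construction of Gromov and Lawson \cite{GL} is equivariant here, and the resulting action is free with quotient $DW_k$.
So $DW_k$ has positive scalar curvature.
This contradicts (\ref{psc}) and (\ref{growth}).
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{dich}]
Take $Y=L(4,1)$.
If $S(W_1)$ is diffeomorphic to $S^4$, then the universal cover of $W_1$ is $S^3\times I$.
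But $W_1$ is not a product.
\end{proof}

\section{Exotic actions on the standard 4-sphere}
\label{standard}
\begin{lem}
\label{S4}
For one of the two framings, surgery on the circle $c\subset M$ gives the standard $S^4$.
Consequently, $E$-surgery on a circle in $S^4$, with a suitable framing, gives $S^4$.
\end{lem}
\begin{proof}
We use the notation of Section~\ref{construct}.
For a primitive class $\alpha\in H_1(\partial M_Q)$, let $M(\alpha)$ be the result of attaching $S^1\times S^1\times D^2$ to $M_Q$ so that $\partial D^2$ goes to $\alpha$.
Then $M=M(\mu+\epsilon\lambda)$.
The manifold $M(\mu)$ is the mapping torus of an orientation-preserving diffeomorphism of $S^3$.
So $M(\mu)=S^1\times S^3$, and $c$ generates its fundamental group.

The pages of $Q$ define a map $\varphi:M_Q\to S^1$ which is invariant under the circle action.
It has degree $1$ on $\mu$ and degree $0$ on $\lambda$ and $c$.
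The diffeomorphism $x\mapsto\varphi(x)^\epsilon\cdot x$ of $M_Q$ fixes the classes $\lambda$ and $c$, and sends $\mu$ to $\mu+\epsilon z$.
By (\ref{c}) it sends $\mu+\epsilon\lambda$ to $\mu+2\epsilon c$.
Hence
$$(M,c)\cong(M(\mu+2\epsilon c),c).$$

Let $x_1,x_2,x_3$ be the three coordinate circles of $\partial(S^1\times S^1\times D^2)$.
In $M(\mu)$ glue them to $c,\lambda,\mu$, and in $M(\mu+2\epsilon c)$ glue them to $c,\lambda,\mu+2\epsilon c$.
The two gluings differ by the linear map $h$ which fixes $x_1,x_2$ and sends $x_3$ to $x_3+2\epsilon x_1$.
In both manifolds $c$ is isotopic to $S^1\times\{1\}\times\{0\}$.

Let $R$ be the result of surgery on this circle in $S^1\times S^1\times D^2$, with the product framing.
Write $S^4$ as surgery on $S^1\times S^3$, and split $S^3$ into two solid tori.
This shows that $R$ is the exterior of an unknotted torus in $S^4$.
Its meridian is $x_2$, and $x_1,x_3$ are the null-homologous push-offs of its standard curves.
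By Montesinos \cite{Mo}, the square of the Dehn twist along a standard curve of the unknotted torus extends over $S^4$.
So $h$ extends over $R$.
Therefore surgery on $c$ in $M$ is diffeomorphic to surgery on a generator in $S^1\times S^3$, which is $S^4$.

The exterior of any circle in $S^4$ is $D^2\times S^2$, so the last statement follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{action}]
Let $A_0$ be the exterior of the 5-twist spun trefoil.
By \cite{Z}, it fibers over $S^1$ with fiber the punctured Poincar\'e sphere, and $\pi_1(A_0)=I^*\times\Z$, where $I^*$ is the binary icosahedral group.
Choose $\gamma\in I^*$ of order $4$.
Let $A_k$ be the result of $E$-surgeries on $k$ disjoint circles in $A_0$ representing $\gamma$.
These circles are trivial in $S^4$, so by Lemma~\ref{S4} we can choose the framings such that
\begin{equation}
\label{cap}
A_k\cup(D^2\times S^2)\cong S^4,
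\end{equation}
with a gluing map independent of $k$.
By Proposition~\ref{top}, $A_k$ is homeomorphic to $A_0$ relative to the boundary.

Now let $G$ act linearly on $S^4$, and let $r\in G$ be a rotation with fixed sphere $S$.
Take a small meridian of $S$ at a point which lies on no other fixed 2-sphere.
Perturb it to a circle $\eta$ in the free part of the action whose translates $g\eta$ are pairwise disjoint.
If $gS=S$, then $g\eta$ is homotopic in $S^4-S$ to a meridian or its inverse.
Otherwise $g\eta$ is null-homotopic in $S^4-S$.

Replace the neighborhoods $\nu(g\eta)$ equivariantly by copies of $A_k$, using the gluing in (\ref{cap}).
The circles $g\eta$ can be isotoped into disjoint balls of $S^4$.
So the result is a connected sum of copies of the manifold (\ref{cap}), and is the standard $S^4$.
Call the resulting $G$-action $\alpha_k$.
The homeomorphism $A_k\to A_0$, used on every copy, conjugates $\alpha_k$ to $\alpha_0$.

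The fixed set of $\alpha_k(r)$ is a 2-sphere.
Let $X_k$ be the closed manifold obtained by replacing its neighborhood with $S^1\times B^3$.
The diffeomorphism type of $X_k$ is an invariant of the smooth conjugacy class of $\alpha_k$.
By construction, $X_0$ is obtained from $S^1\times S^3$ by replacing each $\nu(g\eta)$ with $A_0$.
For a null-homotopic $g\eta$ this is a connected sum with $S^4$.
The remaining circles are isotopic to disjoint sections of $S^1\times S^3\to S^1$, and every diffeomorphism of $S^1\times S^2$ is isotopic to one which preserves the fibration by spheres.
So $X_0$ fibers over $S^1$.
It is a homology $S^1\times S^3$, and hence is spin.

Collapse every copy of $A_0$ except the one at $\eta$ to $S^1\times B^3$.
This gives a homomorphism $\pi_1(X_0)\to\pi_1(A_0)\to I^*$, under which the loop $\gamma$ in the copy at $\eta$ has order $4$.
By Lemma~\ref{test}, $(X_0,\gamma)$ has a test cover of some degree $n$.
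The manifold $X_k$ is obtained from $X_0$ by $E$-surgeries, $k$ of which are on circles homotopic to this $\gamma$.
Proposition~\ref{bound} gives $D_n(X_k)\ge3^k$.
Hence the actions $\alpha_k$ represent infinitely many smooth conjugacy classes.
\end{proof}

\section{Problems}
For $Y=L(4,1)$, the homotopy sphere $S(W_1)$ is obtained from the 4-fold cover $S^1\times\Sigma$ of $M$ by surgery on the preimage of $c$.
Identifying it would decide between the two alternatives of Corollary~\ref{dich}: either it is an exotic sphere, or Conjecture~\ref{chen} is false.

\begin{prob}
Is $S(W_1)$ diffeomorphic to $S^4$?
\end{prob}

\begin{prob}
Does $L(p,q)\times I$ have an exotic smooth structure when $p$ is not divisible by $4$?
\end{prob}

\begin{prob}
Is $W_1$ obtained from $Y\times I$ by a cork twist?
Is there an order $n$ cork, in the sense of \cite{T}, for a collection of $n$ mutually exotic $W_k$?
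\end{prob}

\end{document}
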